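\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Waf}{W_{\mathrm{af}}}
\newcommand{\fl}{\widetilde{Fl}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\gb}{\mathfrak{b}}
\newcommand{\gn}{\mathfrak{n}}
\newcommand{\gl}{\mathfrak{g}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bi}{\mathbf{i}}
\newcommand{\bj}{\mathbf{j}}
\DeclareMathOperator{\Inv}{Inv}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\spin}{spin}
\DeclareMathOperator{\Strong}{Strong}

\title[A graded Littlewood--Richardson formula]{A graded Littlewood--Richardson formula for the affine flag variety}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

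\begin{abstract}
We show that the cohomology ring of the affine flag variety of $SL(n)$ has a deformation whose Schubert structure constants are polynomials in $t$ with nonnegative integer coefficients. Each coefficient is the rank of an explicit matrix, read off from a determinant built on three inversion sets. At $t=1$ this is a manifestly nonnegative formula for all structure constants of the affine flag variety, and at $t=0$ the ring multiplies ordinary Schubert polynomials. Its Pieri rule counts strong strips by spin. It follows that skew strong Schur functions graded by spin are $k$-Schur positive.
\end{abstract}
\maketitle

\section{Introduction}

The cohomology of the affine flag variety $\fl$ of $SL(n)$ has a Schubert basis $\{\xi^w\}$ indexed by the affine symmetric group $\Waf$. The basic problem about this ring is to describe the integers $p^w_{u,v}$ in
\[\xi^u\xi^v=\sum_w p^w_{u,v}\,\xi^w.\]
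They are nonnegative for geometric reasons \cite{KN98}, and the nilHecke ring of Kostant and Kumar \cite{KK86} computes them with cancellation. Lee \cite{Lee17}, building on work of Berg, Saliola and Serrano \cite{BSS14}, settled the case in which one factor is a special class. This is the affine Pieri rule conjectured by Lam, Lapointe, Morse and Shimozono \cite{LLMS10}.

A second theme of the subject is a parameter $t$. The $k$-Schur functions of Lapointe, Lascoux and Morse \cite{LLM03} depend on $t$, but Lam's theorem \cite{Lam08} identifies them with Schubert classes only at $t=1$. A statistic on strong tableaux, called spin, was proposed in \cite{LLMS10} to restore the parameter. Blasiak, Morse, Pun and Summers \cite{BMPS19} proved that the resulting functions are symmetric and Schur positive, and Kato \cite{Kat25} realized them as graded characters. These results concern Grassmannian elements of $\Waf$. In another direction, Elias \cite{Eli17} deformed the Cartan matrix of affine type $A$, and its nilHecke algebra was studied in \cite{EJY24}.

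In this paper we show that the parameter $t$ extends to the whole of $H^*(\fl)$, that the extension is governed by the deformed nilHecke algebra, and that it is positive. We do so by giving one formula for all of the structure constants. Here are the two sides of the formula.

\subsection{The deformed ring}
Let $S=\Q(t)[x_1,\dots,x_n]$, and define $x_j$ for all $j\in\Z$ by $x_{j+n}=tx_j$. The group $\Waf$ acts by $w(x_j)=x_{w(j)}$, and there are divided differences
\[A_i=(x_{i+1}-x_i)^{-1}(1-s_i).\]
Their products along reduced words give operators $A_w$, once a power of $t$ is fixed (Section \ref{sec:nil}). The ring
\[\bar S=S/(x_1x_2\cdots x_n)\]
has a basis $\{\xi_t^w\mid w\in\Waf\}$ dual to these operators. Define $p^w_{u,v}(t)\in\Q(t)$ by
\[\xi_t^u\,\xi_t^v=\sum_w p^w_{u,v}(t)\,\xi_t^w .\]

\subsection{The determinant}
Let $\Inv(w)$ be the set of pairs $p<q$ with $w(p)>w(q)$, up to simultaneous translation by $n$. Let $a,b,a',b'$ be upper triangular $\Z\times\Z$ matrices of indeterminates that are periodic, so that $a_{p+n,q+n}=a_{pq}$ and likewise for the others. Suppose that $\ell(w)=\ell(u)+\ell(v)$. Form the square matrix with rows indexed by $\Inv(w)$ and columns indexed by $\Inv(u)\sqcup\Inv(v)$, whose entry in row $(p,q)$ and column $(k,l)$ is
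\[\sum_{m\in\Z}a_{p,k+mn}\,a'_{l+mn,q}\qquad\text{or}\qquad\sum_{m\in\Z}b_{p,k+mn}\,b'_{l+mn,q},\]
according as the column belongs to $u$ or to $v$. Let $\Delta^w_{u,v}$ be its determinant.

Give the variables with indices $(p,q)$ the degree
\[c(p,q)=\lceil q/n\rceil-\lceil p/n\rceil .\]
Let $M_d$ be the integer matrix whose rows are the monomials in $a,b$, whose columns are the monomials of degree $d$ in $a',b'$, and whose entries are the coefficients of their products in $\Delta^w_{u,v}$.

\begin{thm}\label{main}
For all $u,v,w\in\Waf$ with $\ell(w)=\ell(u)+\ell(v)$,
\[p^w_{u,v}(t)=\sum_{d\ge0}\operatorname{rank}(M_d)\,t^d .\]
In particular $p^w_{u,v}(t)\in\Z_{\ge0}[t]$. Its value at $t=1$ is the structure constant $p^w_{u,v}$ of $H^*(\fl)$.
\end{thm}

For example, let $n=2$, $u=v=s_0$ and $w=s_1s_0$. Then $\Inv(s_0)=\{(0,1)\}$, $\Inv(w)=\{(0,1),(0,3)\}$, and
\[\Delta^w_{u,v}=(a_{00}b_{02}-a_{02}b_{00})\,a'_{11}b'_{11}+a_{00}b_{00}\,(a'_{11}b'_{13}-a'_{13}b'_{11}).\]
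So $p^w_{u,v}(t)=1+t$.

For the special elements $\rho_m=s_{m-1}\cdots s_1s_0$, the grading is spin.

\begin{thm}\label{tpieri}
Let $m\geq1$, and let $e$ be the spin of the unique strong strip from the identity to $\rho_m$, which is $0$ if $m<n$. Then
\[t^e\,p^w_{\rho_m,u}(t)=\sum_P t^{\spin(P)},\]
where $P$ runs over the strong strips of size $m$ from $u$ to $w$.
\end{thm}

As consequences, $p^w_{u,v}(0)$ is a structure constant of ordinary Schubert polynomials (Theorem \ref{zero}), and every skew strong Schur function graded by spin is a $\Z_{\ge0}[t]$-linear combination of $k$-Schur functions (Theorem \ref{strong}). Theorem \ref{main} expresses each coefficient as a dimension. It is not a rule that counts tableaux, and we do not obtain such a rule.

The method has several antecedents. For finite flag varieties, putting $a'=a^{-1}$ and $b'=b^{-1}$ gives the determinant in Purbhoo's vanishing criterion \cite{Pur06}. The idea of evaluating such a determinant at two different solutions of a Schubert problem, used in Proposition \ref{lower}, is due to Belkale \cite{Bel04} and to Derksen, Schofield and Weyman \cite{DSW07} in the Grassmannian case. Watanabe \cite{Wat15} expressed the structure constants of ordinary Schubert polynomials as dimensions of spaces of homomorphisms between Kra\'skiewicz--Pragacz modules. The triangularity in Proposition \ref{pieriineq} is an affine form of the one behind his Monk and Pieri filtrations \cite{Wat15,Wat16}. In place of the character formula and the highest weight theory that he uses, we use a residue identity on Bott--Samelson varieties together with Lee's Pieri rule.

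Section 2 fixes notation and introduces a family of determinants that contains $\Delta^w_{u,v}$. Section 3 constructs the basis $\xi_t^w$ and proves its Chevalley formula. Section 4 obtains a lower and an upper bound for ranks from the geometry of $\fl$. Section 5 proves a graded inequality and combines it with these bounds to prove Theorems \ref{main} and \ref{tpieri}. Section 6 gives the two applications.

\section{Preliminaries}

\subsection{Affine symmetric group}
Fix $n\ge2$. The group $\Waf$ consists of the bijections $w$ of $\Z$ with $w(j+n)=w(j)+n$ and $\sum_{j=1}^n(w(j)-j)=0$. For $p\not\equiv q \pmod n$, the reflection $t_{pq}$ exchanges $p+mn$ and $q+mn$ for all $m$, and $s_i=t_{i,i+1}$. A \emph{box} is a pair $(p,q)$ with $p<q$, up to simultaneous translation by $n$. We call $p$ its row and $q$ its column. The set $\Inv(w)$ has $\ell(w)$ boxes. Put
\[\kappa_j(w)=\#\{p<j\mid w(p)>w(j)\}.\]
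The map $w\mapsto(\kappa_1(w),\dots,\kappa_n(w))$ is a bijection from $\Waf$ onto the vectors in $\Z_{\ge0}^n$ that have a zero entry \cite{BB96}.

Let $p<q$ and $p\not\equiv q$. Then $u\lessdot ut_{pq}$ in Bruhat order if and only if $u(p)<u(q)$ and no $r$ with $p<r<q$ has $u(p)<u(r)<u(q)$ \cite[Section 8.3]{BB05}. Testing $r=p+n$ shows that a cover satisfies
\begin{equation}\label{short}
q-p<n\quad\text{or}\quad u(q)-u(p)<n .
\end{equation}
To a cover we attach the numbers
\[\alpha=\#\{r>q\mid u(p)<u(r)<u(q)\},\qquad \beta=\#\{r<p\mid u(p)<u(r)<u(q)\}.\]

\subsection{Strong strips and spin}
Let $0\le i<n$. A \emph{marked cover of $u$ at $i$} is a pair of integers $(p,q)$ with $p\le i<q$ and $u\lessdot ut_{pq}$. Here different translates count as different pairs. Its \emph{mark} is $u(p)$, and its \emph{spin} is
\[\spin(p,q)=\beta\,c(p,q)+c(i+1,q).\]
A \emph{strong strip at $i$} of size $m$ from $u$ to $w$ is an upward chain of $m$ marked covers at $i$ whose marks strictly increase. Its spin is the sum of their spins. When $i$ is not mentioned it is $0$. Put $\rho_{i,m}=s_{i+m-1}\cdots s_{i+1}s_i$.

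\begin{thm}[Lee \cite{Lee17}]\label{lee}
The coefficient of $\xi^w$ in $\xi^{\rho_{i,m}}\xi^u$ is the number of strong strips at $i$ of size $m$ from $u$ to $w$.
\end{thm}

A \emph{strong tableau} $T$ of shape $w/u$ is a chain of strong strips from $u$ to $w$. If their sizes are $m_1,m_2,\dots$, put $X^T=X_1^{m_1}X_2^{m_2}\cdots$, and let $\spin(T)$ be the total spin. Define
\[\Strong_{w/u}(X;t)=\sum_T t^{\spin(T)}X^T .\]
Let $W^0$ be the set of $v$ with $v(1)<\dots<v(n)$. These elements correspond to $n$-cores. A marked cover between two of them adds $c(p,q)$ ribbons of height $\beta+1$, and $c(1,q)$ of these have smaller contents than the marked ribbon. So our spin restricts to that of \cite{LLMS10}, and $\Strong_{v/\mathrm{id}}(X;t)$ is the $k$-Schur function $s^{(k)}_v(X;t)$ of \cite{LLMS10,BMPS19}, with $k=n-1$.

\subsection{Periodic matrices}
Let $\gl$ be the algebra of periodic complex matrices $(g_{pq})_{p,q\in\Z}$ with $g_{pq}=0$ for $p-q\gg0$. It is isomorphic to $\operatorname{Mat}_n(\C((z)))$. Let $\gb$, $\gn$ and $\gb^-$ be its upper triangular, strictly upper triangular and lower triangular parts. Let $e_{pq}$ have entries $1$ at the positions $(p+mn,q+mn)$ and $0$ elsewhere. Put
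\[\eta_u=\bigwedge_{(p,q)\in\Inv(u)}e_{pq}\in\textstyle\bigwedge\gn,\]
in any fixed order. Left and right multiplication by elements of $\gb$ extend to algebra endomorphisms of $\bigwedge\gn$.

For a cover $u\lessdot ut_{pq}$, let $L$ and $R$ be the derivations of $\bigwedge\gn$ induced by left and right multiplication by $e_{pq}$. Thus $L$ changes a row $q$ to $p$, and $R$ changes a column $p$ to $q$. Since $e_{pq}^2=0$, left and right multiplication by $1+\sigma e_{pq}$ act as $\exp(\sigma L)$ and $\exp(\sigma R)$.

\begin{lem}\label{moves}
Let $u\lessdot ut_{pq}$.
\begin{enumerate}
\item The set $\Inv(ut_{pq})$ is obtained from $\Inv(u)$ by changing row $q$ to $p$ in $\alpha$ boxes, changing column $p$ to $q$ in $\beta$ boxes, and adding $(p,q)$. A box may undergo both changes.
\item We have $L^{\alpha+1}\eta_u=R^{\beta+1}\eta_u=0$ and $L^\alpha R^\beta\eta_u\wedge e_{pq}=\pm\alpha!\,\beta!\,\eta_{ut_{pq}}$.
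\item If $r<q$ and $u(r)>u(p)$, then $R^\beta\eta_u\wedge e_{rq}=0$.
\item If $r>p$ and $u(r)<u(q)$, then $L^\alpha\eta_u\wedge e_{pr}=0$.
\end{enumerate}
\end{lem}

\begin{proof}
Sort the boxes by the number of their indices congruent to $p$ or $q$. Those with no such index are unaffected.

Next fix $r\not\equiv p,q$, and consider the two boxes joining $r$ to $p$ and to $q$. If $u(r)$ is not between $u(p)$ and $u(q)$, then $u$ and $ut_{pq}$ have the same inversions among these two. Neither can be moved: for $r>q$ or $r<p$ both or none are inversions, and for $p<r<q$ they are killed by $L$ and $R$. If $u(r)$ is between, then either $r>q$ and $L$ takes the inversion $(q,r)$ of $u$ to the inversion $(p,r)$ of $ut_{pq}$, or $r<p$ and $R$ takes $(r,p)$ to $(r,q)$.

Finally take the boxes with two such indices, and put $d=u(q)-u(p)$. If $d<n$, the inversions of $u$ among them are the $(p,q+mn)$ with $p-q<mn<0$. These are killed by $L$ and $R$, and $ut_{pq}$ has the same ones together with $(p,q)$. If $d>n$, then $q-p<n$ by \eqref{short}, and the inversions of $u$ are the $(q,p+mn)$ with $0<mn<d$. Each contributes once to $\alpha$ and once to $\beta$, and $LR$ takes it to $(p,q+mn)$. These boxes and $(p,q)$ are the inversions of $ut_{pq}$. This proves (1) and (2).

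For (3), if $u(r)>u(q)$, apply $R^\beta$ to $\eta_u\wedge e_{rq}=0$ and use $Re_{rq}=0$. Otherwise the cover condition gives $r<p$, so $\eta_u\wedge e_{rp}=0$. Apply $R^{\beta+1}$ to this and use (2). Part (4) is symmetric.
\end{proof}

\subsection{Brackets and their ranks}
Let $K$ be a polynomial in two sets of variables, unprimed and primed. Its \emph{rank} $\rk K$ is the rank of its matrix of coefficients, with unprimed monomials as rows and primed monomials as columns. It is also the rank of its matrix of values. If the primed variables are graded, let $K_d$ be the part of degree $d$ in them, and put
\[\rk_tK=\sum_d(\rk K_d)\,t^d .\]
Inequalities between polynomials in $t$ are meant coefficientwise.

\begin{lem}\label{tri}
Let $\mu$ run over a finite totally ordered set. Let $\phi_\mu$ be a linear map on polynomials in the unprimed variables, and let $\psi_\mu$ be a linear map on polynomials in the primed variables that lowers degrees by $d_\mu$. If $\phi_\mu\psi_\nu K=0$ whenever $\mu>\nu$, then
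\[\rk_tK\ge\sum_\mu t^{d_\mu}\rk_t(\phi_\mu\psi_\mu K).\]
\end{lem}

\begin{proof}
For each $d$, the block matrix $(\phi_\mu\psi_\nu K_d)_{\mu,\nu}$ has rank at most $\rk K_d$. It is block triangular, with diagonal blocks $(\phi_\mu\psi_\mu K)_{d-d_\mu}$.
\end{proof}

A \emph{factor} is one of the following elements of $\bigwedge\gn$ with polynomial coefficients. Each occurrence of a factor has its own variables.
\begin{itemize}
\item For $u\in\Waf$, put $[u]=a\,\eta_u\,a'$, with $a,a'$ as in the introduction.
\item For $0\le i<n$ and $m\ge1$, the \emph{Pieri factor} is $\zeta_{i,m}=yy'_1\wedge\dots\wedge yy'_m$. Here $y=(y_p)_{p\le i}$ is a column vector, each $y'_j=(y'_{j,q})_{q>i}$ is a row vector, and $yy'_j=\sum_{p,q}y_p\,y'_{j,q}\,e_{pq}$. We set $\deg y_p=c(p,i+1)$ and $\deg y'_{j,q}=c(i+1,q)$.
\end{itemize}
The \emph{bracket} $\langle f_1,\dots,f_r\rangle_w$ of a list of factors is the coefficient of $\eta_w$ in $f_1\wedge\dots\wedge f_r$. It is a polynomial, since we may compute modulo the ideal spanned by the $e_{pq}$ with $q-p$ large. Reordering the factors changes only its sign, and
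\[\Delta^w_{u,v}=\pm\langle[u],[v]\rangle_w .\]
A bracket is homogeneous in all of its variables together. Its parts $K_d$ therefore involve disjoint sets of rows and disjoint sets of columns, so $\rk K$ is the value of $\rk_tK$ at $t=1$.

\section{Deformed nilHecke algebra}\label{sec:nil}

\subsection{Definition}
The operators $A_i$, $i\in\Z$, preserve $S$ and satisfy $A_{i+n}=t^{-1}A_i$ and $A_i^2=0$. They commute when the $s_i$ do. For $n\ge3$ we have $A_iA_{i+1}A_i=A_{i+1}A_iA_{i+1}$, because these are the usual divided differences in $x_i,x_{i+1},x_{i+2}$. Up to rescaling the roots, this is the nilHecke algebra of \cite{Eli17,EJY24}.

The product of the $A_i$ along a word is therefore zero unless the word is reduced. For a reduced word of $w$, it depends only on $w$ up to a power of $t$. We fix this power by requiring that
\[A_w=\sum_{u\le w}C^w_u\,u,\qquad C^w_w=\prod_{(p,q)\in\Inv(w),\ 1\le q\le n}(x_{w(q)}-x_{w(p)})^{-1},\]
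where the $C^w_u$ lie in the fraction field of $S$. The product $x_1\cdots x_n$ is $\Waf$-invariant, so $\Waf$ and the $A_w$ act on $\bar S$.

\subsection{The Schubert basis}

\begin{lem}
There is a unique homogeneous basis $\{\xi^w_t\}$ of $\bar S$ such that the constant term of $A_v\xi_t^w$ is $\delta_{vw}$ for all $v,w\in\Waf$.
\end{lem}

\begin{proof}
The monomials with a zero exponent form a basis of $\bar S$. Hence the dimension of $\bar S$ in degree $\ell$ is the number of elements of length $\ell$. It suffices to show that a homogeneous $f\in\bar S$ of degree $\ell>0$, killed by all $A_w$ with $\ell(w)=\ell$, is zero. By induction on $\ell$, we have $A_if=0$ for all $i$, so $f$ is $\Waf$-invariant. The translation $j\mapsto j+n\lambda_j$, where $\sum_{j=1}^n\lambda_j=0$, multiplies $x_1^{m_1}\cdots x_n^{m_n}$ by $t^{\sum\lambda_jm_j}$. Only the powers of $x_1\cdots x_n$ are fixed by all translations, so $f=0$.
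\end{proof}

\subsection{Chevalley formula}
For $0\le i<n$ put
\[\omega_i=\sum_{j>i}x_j=\frac{x_{i+1}+\dots+x_{i+n}}{1-t}.\]
These $n$ elements span the linear forms, so they generate $\bar S$.

\begin{prop}\label{chev}
We have $\omega_i\,\xi^u_t=\sum t^{\spin(p,q)}\,\xi_t^{ut_{pq}}$, summed over the marked covers of $u$ at $i$.
\end{prop}

\begin{proof}
For a linear form $\lambda$ we have $A_j\lambda=s_j(\lambda)A_j+A_j(\lambda)$. Moving $\omega_i$ through a reduced word gives
\[A_w\,\omega_i=w(\omega_i)A_w+\sum_{u\lessdot w}\gamma_uA_u\]
with scalars $\gamma_u$, and $\gamma_u$ is the coefficient of $\xi_t^w$ in $\omega_i\xi^u_t$. Write $w=ut_{pq}$ with $p<q$ and $1\le q\le n$, and put $\delta=x_{u(q)}-x_{u(p)}$. Comparing the coefficients of $u$ gives
\[\gamma_u=\frac{u(\omega_i)-w(\omega_i)}{\delta}\cdot\frac{\delta\,C^w_u}{C^u_u}.\]
The first quotient is $\sum t^m$ over the $m$ with $p+mn\le i<q+mn$. For such $m$ we have $m=c(i+1,q+mn)$.

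Since $\gamma_u$ is a scalar, we may evaluate the second quotient on the hyperplane $\delta=0$. There $x_{u(j)}=x_{w(j)}$ for all $j$. Call this function $\bar x_j$, so that $\bar x_p=\bar x_q$. The element $u$ arises from a reduced word of $w$ by deleting a unique letter. Deleting it changes one sign and reflects the later roots in the hyperplane, so $\delta C^w_u=-\delta C^w_w$ on the hyperplane. The second quotient therefore equals
\[\prod_{(k,l)\in\Inv(u)}(\bar x_l-\bar x_k)\Big/\prod_{(k,l)\in\Inv(w)\setminus\{(p,q)\}}(\bar x_l-\bar x_k),\]
with $1\le l\le n$ in both products. Match the factors by Lemma \ref{moves}(1). A change of row does not alter a factor. A box $(k,p)$ that moves to $(k,q)$ must be translated by $c(p,q)n$ to have its column in $[1,n]$, and so contributes $t^{c(p,q)}$. The quotient is $t^{\beta c(p,q)}$.
\end{proof}

\section{Affine flag varieties}

Let $G$ be the group of elements of $\gl$ whose determinant over $\C((z))$ is a nonzero constant. Put $B=G\cap\gb$ and $B^-=G\cap\gb^-$, so that $\fl=G/B$. We identify $w\in\Waf$ with its permutation matrix. Let $X_w$ and $X^w$ be the closures of $BwB/B$ and $B^-wB/B$. The classes $\xi^w$ are dual to the classes $[X_w]$. Let $E_i$ be the space of column vectors supported in $\Z_{\le i}$. A point $gB$ gives the chain of lattices $F_i=gE_i$.

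\subsection{A lower bound}
We use the following form of Kleiman's theorem, from the subsection ``Kleiman's lemma'' of \cite{Res17}. Let $u,v\le w$ and $\ell(w)=\ell(u)+\ell(v)$. For a suitable $h\in B$, the intersection $X_w\cap X^u\cap hX^v$ consists of $p^w_{u,v}$ points. Each lies in the three open orbits, and at each of them the tangent space of $X_w$ maps isomorphically onto the sum of the normal spaces of $X^u$ and $hX^v$.

\begin{prop}\label{lower}
We have $\rk\Delta^w_{u,v}\ge p^w_{u,v}$.
\end{prop}

\begin{proof}
We may assume $p^w_{u,v}>0$, so that $u,v\le w$. Write the intersection points as $g_\mu B$, with
\[g_\mu\in Bw,\qquad g_\mu\in B^-u\,a_\mu,\qquad h^{-1}g_\mu\in B^-v\,b_\mu,\qquad a_\mu,b_\mu\in B.\]
Let $\mathfrak t$ be the span of the $e_{qp}$ with $(p,q)\in\Inv(w)$, so that $w^{-1}\gb w+\gb=\mathfrak t\oplus\gb$. The space $N_u=\gl/(\gb+u^{-1}\gb^-u)$ has the basis $\{e_{lk}\mid(k,l)\in\Inv(u)\}$. Define
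\[\varphi_{\mu\nu}\colon\mathfrak t\to N_u\oplus N_v,\qquad\theta\mapsto(a_\mu\theta a_\nu^{-1},\ b_\mu\theta b_\nu^{-1}).\]
The $(l,k)$ entry of $a_\mu e_{qp}a_\nu^{-1}$ is the $(p,q)$ entry of $a_\nu^{-1}e_{kl}a_\mu$. So, up to sign, $\det\varphi_{\mu\nu}$ is the value of $\Delta^w_{u,v}$ at $(a,b;a',b')=(a_\nu^{-1},b_\nu^{-1};a_\mu,b_\mu)$.

The map $\varphi_{\mu\mu}$ is the map from the tangent space to the two normal spaces at $g_\mu B$, so it is invertible. For $\mu\ne\nu$, put $\theta=g_\mu^{-1}g_\nu$. It lies in $w^{-1}\gb w$ and not in $\gb$, so its component in $\mathfrak t$ is nonzero. Moreover $a_\mu\theta a_\nu^{-1}\in u^{-1}B^-u$ and $b_\mu\theta b_\nu^{-1}\in v^{-1}B^-v$. Since $\gb$ is an algebra, that component lies in the kernel of $\varphi_{\mu\nu}$. Thus the matrix of values of $\Delta^w_{u,v}$ contains an invertible diagonal matrix of size $p^w_{u,v}$.
\end{proof}

\subsection{An upper bound}

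\begin{prop}\label{upper}
Let $m_1+\dots+m_r=\ell(w)$, and let $N$ be the coefficient of $\xi^w$ in $\prod_s\xi^{\rho_{i_s,m_s}}$. Then
\[\rk\,\langle\zeta_{i_1,m_1},\dots,\zeta_{i_r,m_r}\rangle_w\le N.\]
\end{prop}

\begin{proof}
\emph{Step 1: a map of degree $N$.} Fix a reduced word $w=s_{j_1}\cdots s_{j_\ell}$, and let $\mathfrak p_j$ be the algebra $\gb\oplus\C e_{j+1,j}$. The Bott--Samelson variety $Z$ consists of the sequences $(g_1B,\dots,g_\ell B)$ with $g_{k-1}^{-1}g_k\in\mathfrak p_{j_k}$, where $g_0=1$. Put $F_i=g_\ell E_i$. For $M$ large, put $V=E_M/E_{-M}$ and $\bar F_i=F_i/E_{-M}$.

The Chern class $c_m(V/\bar F_i)$ is the pullback of $\xi^{\rho_{i,m}}$. Indeed, pushing forward along the $\mathbb P^1$-fibration that forgets $F_j$ kills it if $j\not\equiv i$, and gives $c_{m-1}(V/\bar F_{i+1})$ if $j\equiv i$. So it takes the value $1$ on $[X_{\rho_{i,m}}]$, and $0$ on the other Schubert classes of that dimension.

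Let $Y$ be the product of Grassmannians that parametrizes tuples $H=(H_1,\dots,H_r)$ of subspaces of $V$, with $\dim H_s=\dim V/\bar F_{i_s}-m_s+1$. Let $\mathcal X\subset Z\times Y$ be defined by $\bar F_{i_s}\cap H_s\ne0$ for all $s$. It is a bundle over $Z$ whose fiber is a product of special Schubert varieties of codimensions $m_s$. So it is irreducible, $\dim\mathcal X=\dim Y$, and the projection $f\colon\mathcal X\to Y$ has degree $N$. The open subset $\mathcal X^\circ$ where every $\bar F_{i_s}\cap H_s$ is a line is smooth, and its complement has codimension at least $3$.

\emph{Step 2: a function of two points.} Let $\bx,\bx'\in\mathcal X^\circ$, and choose representatives $g_k$ and $g_k'$ of their points in $Z$. Put
\[\gb_k=g_k'\,\gb\,g_k^{-1},\qquad\theta_k=g_k'\,e_{j_k+1,j_k}\,g_k^{-1}.\]
Then
\begin{equation}\label{chain}
\gb_{k-1}\subset g'_k\,\mathfrak p_{j_k}\,g_k^{-1}=\C\theta_k\oplus\gb_k .
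\end{equation}
For $M$ large, every element of these spaces induces maps $\bar F_{i_s}\to V/\bar F'_{i_s}$, and elements of $\gb_\ell$ induce zero. Choose a generator $y_s$ of $\bar F_{i_s}\cap H_s$, and a basis $y'_{s,1},\dots,y'_{s,m_s}$ of the annihilator of $\bar F'_{i_s}+H'_s$. Define
\[K(\bx,\bx')=\det\big(y'_{s,j}(\theta_k\,y_s)\big),\]
with rows indexed by $k$ and columns by $(s,j)$. This has three properties.

(a) \emph{Changing the choices multiplies $K$ by two nonzero factors, one depending only on the change at $\bx$ and one only on the change at $\bx'$.} This is clear for the $y_s$ and $y'_{s,j}$. Changing $g_k$ or $g'_k$ multiplies $\theta_k$ by such a factor and adds an element of $\gb_k$. By \eqref{chain}, that element adds to row $k$ a combination of later rows.

(b) \emph{With local holomorphic choices, $K(\bx,\bx)$ is the Jacobian of $f$ times a unit.} Multiplying $g_k,\dots,g_\ell$ on the left by $1+\epsilon\theta_k$ gives a tangent vector to $Z$, and these $\ell$ vectors form a basis. The normal space of the $s$-th Schubert condition is $\operatorname{Hom}(\bar F_{i_s}\cap H_s,\,V/(\bar F_{i_s}+H_s))$. So our matrix is the derivative along $Z$ of local equations of $\mathcal X^\circ$ in $Z\times Y$.

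(c) \emph{If $f(\bx)=f(\bx')$ and $\bx\ne\bx'$, then $K(\bx,\bx')=0$.} Starting from $1\in\gb_0$, use \eqref{chain} repeatedly to write $1=\sum_k\lambda_k\theta_k+\theta$ with $\theta\in\gb_\ell$. If all $\lambda_k$ vanished, then $1\in\gb_k$ for every $k$, which forces $\bx=\bx'$. Since $y_s\in H_s=H'_s$, we have $y'_{s,j}(y_s)=0$. So the $\lambda_k$ give a nontrivial relation among the rows.

Now take both points over $g_k=s_{j_1}\cdots s_{j_k}$. Then the $\theta_k$ are the matrices $we_{qp}w^{-1}$ with $(p,q)\in\Inv(w)$. As $H$ and $H'$ vary, $y_s$ can be any nonzero vector of $\bar F_{i_s}$, and the $y'_{s,j}$ can be any independent covectors annihilating $\bar F_{i_s}$. The coefficient of $e_{pq}$ in $yy'$ is $y'(e_{qp}y)$. So after translating by $w^{-1}$, this restriction of $K$ is the bracket in the statement, up to sign. All values of its variables in a dense set occur, and they already occur with $\bx=\bx'$.

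If $N=0$, then $f$ is not dominant, so the bracket vanishes by (b).

\emph{Step 3: a residue identity.} Let $N>0$. Fix $\bx$ and $\bx'$ with their choices. By (a),
\[\Theta(\bz)=\frac{K(\bx,\bz)\,K(\bz,\bx')}{K(\bz,\bz)}\]
is a well-defined rational function on $\mathcal X^\circ$. Put $\Psi(H)=\sum_{f(\bz)=H}\Theta(\bz)$.

Let $Y^\circ$ be the open set over which $f$ is finite with fibers in $\mathcal X^\circ$. Since $\mathcal X$ is irreducible, its complement has codimension at least $2$. Let $\Omega$ be a local holomorphic volume form on $Y^\circ$. By (b), the form $\Theta f^*\Omega$ is holomorphic. Its trace $\Psi\,\Omega$ under the finite map $f$ is therefore holomorphic. So $\Psi$ is regular on $Y^\circ$, hence on the smooth projective variety $Y$, and it is constant.

For general $\bx$, evaluate $\Psi$ at $f(\bx)$. By (c), only $\bz=\bx$ contributes, and the value is $K(\bx,\bx')$. Thus if $\bz_1,\dots,\bz_N$ is one fixed general fiber,
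\[K(\bx,\bx')=\sum_{\mu=1}^N\frac{K(\bx,\bz_\mu)\,K(\bz_\mu,\bx')}{K(\bz_\mu,\bz_\mu)}.\]
By continuity this holds for all $\bx,\bx'\in\mathcal X^\circ$. So $K$ has rank at most $N$, and so does its restriction from Step 2.
\end{proof}

\section{Pieri factors and the Littlewood--Richardson formula}

The following inequality is the point at which spin enters. For a strong strip $P$ starting at $u$, let $u_P$ denote its endpoint.

\begin{prop}\label{pieriineq}
For any list $f$ of further factors,
\[\rk_t\langle[u],\zeta_{i,m},f\rangle_w\ \ge\ \sum_Pt^{\spin(P)}\rk_t\langle[u_P],f\rangle_w,\]
where $P$ runs over the strong strips at $i$ of size $m$ starting at $u$.
\end{prop}

\begin{proof}
For $h\in\Z$, let $K(u,m,h)$ be the coefficient of $\eta_w$ in
\[a\,\big(\eta_u\wedge yy'_1\wedge\dots\wedge yy'_m\big)\,a'\wedge f,\]
where $y$ is supported on $\{r\le i\mid u(r)\ge h\}$. It is obtained from $\langle[u],\zeta_{i,m},f\rangle_w$ by the substitutions $y\mapsto ay$ and $y'_j\mapsto y'_ja'$, which do not increase $\rk_t$. We show that
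\begin{equation}\label{step}
\rk_tK(u,m,h)\ge\sum_{(p,q)}t^{\spin(p,q)}\,\rk_tK(ut_{pq},\,m-1,\,u(p)+1),
\end{equation}
summed over the marked covers of $u$ at $i$ with $u(p)\ge h$. As $K(u,0,h)=\langle[u],f\rangle_w$, the proposition follows by iterating \eqref{step} from a sufficiently negative $h$.

Order these marked covers lexicographically by $(u(p),u(q))$. We apply Lemma \ref{tri}.

\emph{The maps $\psi_\nu$.} Let $\nu=(p',q')$, with derivation $R_\nu$ and number $\beta=\beta_\nu$. Substitute
\[a'\mapsto(1+\sigma e_{p'q'})\,a',\qquad y'_j\mapsto y'_j\,(1-\sigma e_{p'q'}),\]
where $\deg\sigma=c(p',q')$. Then take the coefficient of $\sigma^{\beta}y'_{1,q'}$. This lowers degrees by $\spin(\nu)$. The substitution affects only $\eta_u$, so $\psi_\nu$ replaces $\eta_u\wedge yy'_1$ by
\[\frac1{\beta!}\,R_\nu^\beta\eta_u\wedge\sum_ry_r\,e_{rq'}.\]
By Lemma \ref{moves}(3), the terms with $u(r)>u(p')$ vanish.

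\emph{The maps $\phi_\mu$.} Let $\mu=(p,q)$, with derivation $L_\mu$ and number $\alpha=\alpha_\mu$, and put $u'=ut_{pq}$. Let $\tilde y$ be a new vector of variables supported on $\{r\le i\mid u'(r)>u(p)\}$. This set contains $p$, and it contains no $r\equiv q$.

Suppose it contains $p+kn$ with $k<0$. Then $u(q)-u(p)>n$, so $q-p<n$ by \eqref{short}. Hence $q+kn\le i$, and $u(q+kn)>u(p)$. Form a vector $y(\sigma)$ from $\tilde y$ by moving each such entry $\tilde y_{p+kn}$ to position $q+kn$ and multiplying it by $\sigma^{-1}$. Then $y(\sigma)$ is supported on $\{r\le i\mid u(r)\ge u(p)\}$, its entry in position $p$ is $\tilde y_p$, and
\[(1+\sigma e_{pq})\,y(\sigma)=\tilde y+O(\sigma^{-1}).\]
Let $\phi_\mu$ substitute $a\mapsto a(1+\sigma e_{pq})$ and $y\mapsto y(\sigma)$, and then take the coefficient of $\sigma^\alpha$.

\emph{Triangularity.} If $u(p)>u(p')$, every $r$ in the support of $y(\sigma)$ has $u(r)>u(p')$. So $\phi_\mu\psi_\nu K(u,m,h)=0$.

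If $p=p'$, only the term $r=p$ survives, and $e_{pq'}$ is fixed by left multiplication by $1+\sigma e_{pq}$. Since $L_\mu$ and $R_\nu$ commute and $L_\mu^{\alpha+1}\eta_u=0$, the coefficient of $\sigma^\alpha$ is the top one. So $\phi_\mu\psi_\nu K(u,m,h)$ is the coefficient of $\eta_w$ in
\[\frac{\tilde y_p}{\alpha!\,\beta!}\;a\,\big(L_\mu^\alpha R_\nu^\beta\eta_u\wedge e_{pq'}\wedge\tilde yy'_2\wedge\dots\wedge\tilde yy'_m\big)\,a'\wedge f.\]
If $u(q)>u(q')$, this vanishes by Lemma \ref{moves}(4) and $R_\nu e_{pq'}=0$. If $q=q'$, it equals $\pm\tilde y_p\,K(u',m-1,u(p)+1)$ by Lemma \ref{moves}(2). Multiplication by an unprimed variable does not change $\rk_t$, so Lemma \ref{tri} gives \eqref{step}.
\end{proof}

Define linear operators on $\bar S$ by
\[D_{i,m}\,\xi^u_t=\sum_Pt^{\spin(P)}\,\xi_t^{u_P},\]
with $P$ as in Proposition \ref{pieriineq}. By Proposition \ref{chev}, $D_{i,1}$ is multiplication by $\omega_i$.

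\begin{prop}\label{exact}
If $m_1+\dots+m_r=\ell(w)$, then $\rk_t\langle\zeta_{i_1,m_1},\dots,\zeta_{i_r,m_r}\rangle_w$ is the coefficient of $\xi^w_t$ in $D_{i_r,m_r}\cdots D_{i_1,m_1}(1)$.
\end{prop}

\begin{proof}
Insert the factor $[\mathrm{id}]=1$ and apply Proposition \ref{pieriineq} $r$ times. Setting $a=a'=1$ shows that $\rk_t\langle[w]\rangle_w\ge1$. So the graded rank is at least the stated coefficient. At $t=1$, that coefficient is the number $N$ of Proposition \ref{upper}, by Theorem \ref{lee}. So the inequality is an equality at $t=1$, and therefore in every degree.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
For a sequence $\bi=(i_1,\dots,i_r)$, write
\[\omega_{i_1}\cdots\omega_{i_r}=\sum_uN_u(\bi)\,\xi^u_t .\]
By Proposition \ref{chev} and Theorem \ref{lee}, $N_u(\bi)$ lies in $\Z_{\ge0}[t]$, and its value at $t=1$ is the coefficient of $\xi^u$ in $\xi^{s_{i_1}}\cdots\xi^{s_{i_r}}$. Since the $\omega_i$ generate $\bar S$, the functions $\bi\mapsto N_u(\bi)$ are linearly independent over $\Q(t)$.

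Let $\bi$ and $\bj$ have total length $\ell(w)$, and consider the bracket of all the corresponding factors $\zeta_{i,1}$. By Proposition \ref{exact}, its graded rank is $N_w(\bi\bj)$. Now insert two factors $[\mathrm{id}]$. Use Proposition \ref{pieriineq} to absorb the factors from $\bi$ into the first, and those from $\bj$ into the second. This gives
\begin{equation}\label{sandwich}
N_w(\bi\bj)\ \ge\ \sum_{u,v}N_u(\bi)\,N_v(\bj)\,\rk_t\Delta^w_{u,v}.
\end{equation}
At $t=1$, the left side is $\sum N_u(\bi)N_v(\bj)\,p^w_{u,v}$, which is at most the right side by Proposition \ref{lower}. So \eqref{sandwich} is an equality in every degree. Moreover $\rk\Delta^w_{u,v}=p^w_{u,v}$ whenever $N_u(\bi)N_v(\bj)\ne0$, and every pair $u,v$ satisfies this for some $\bi,\bj$.

On the other hand, multiplying in $\bar S$ gives
\begin{equation}\label{system}
N_w(\bi\bj)=\sum_{u,v}N_u(\bi)\,N_v(\bj)\,p^w_{u,v}(t).
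\end{equation}
By linear independence, $p^w_{u,v}(t)=\rk_t\Delta^w_{u,v}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tpieri}]
The graded rank in Proposition \ref{exact} does not depend on the order of the factors. Hence
\[D_{0,m}(\omega_{i_1}\cdots\omega_{i_r})=\omega_{i_1}\cdots\omega_{i_r}\,D_{0,m}(1),\]
and $D_{0,m}$ is multiplication by $D_{0,m}(1)$. By Theorem \ref{lee}, there is exactly one strong strip of size $m$ starting at the identity, and it ends at $\rho_m$. So $D_{0,m}(1)=t^e\xi_t^{\rho_m}$. For $m<n$ this strip consists of the covers $(0,1),\dots,(0,m)$, each of spin $0$.
\end{proof}

\section{Applications}

We first identify the constant terms. For $w\in\Waf$, let $\bar w\in S_\infty$ be the permutation with Lehmer code $(\kappa_n(w),\dots,\kappa_1(w),0,0,\dots)$, and let $\mathfrak S_{\bar w}$ be its Schubert polynomial.

\begin{thm}\label{zero}
The constant term $p^w_{u,v}(0)$ is the coefficient of $\mathfrak S_{\bar w}$ in $\mathfrak S_{\bar u}\mathfrak S_{\bar v}$.
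\end{thm}

\begin{proof}
The Schubert polynomials whose codes are supported in the first $n$ positions form a basis of $\Q[y_1,\dots,y_n]$. Adding $1$ to all $n$ entries of the code multiplies the polynomial by $y_1\cdots y_n$; see \cite{Mac91}. So the $\mathfrak S_{\bar w}$ form a basis of $\Q[y_1,\dots,y_n]/(y_1\cdots y_n)$, and the other basis elements vanish in this quotient.

We claim that Proposition \ref{chev} at $t=0$ is Monk's rule for $y_1+\dots+y_{n-i}$ in the quotient. Granting this, the structure constants of the quotient satisfy \eqref{system} at $t=0$. That system has a unique solution, because these linear forms generate the quotient, and the theorem follows.

Put $u^*(j)=n+1-u(n+1-j)$. The sequence $\bar u(1),\bar u(2),\dots$ is obtained from $u^*(1),u^*(2),\dots$ by sorting the entries after the $n$-th and standardizing. The marked covers of $u$ at $i$ with spin $0$ correspond to the covers $u^*\lessdot u^*t_{pq}$ with $1\le p\le n-i<q$ for which $q\le n$ or $\alpha=0$.

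Those with $q\le n$ match the terms $\bar ut_{pq}$ of Monk's rule with $q\le n$, since $t_{pq}$ then preserves the set of entries after the $n$-th.

For the rest, fix $p$, and let $u^*(q)$ be the least entry after position $p$ that exceeds $u^*(p)$. Monk's rule has a term that exchanges position $p$ with a position beyond $n$ exactly when $q>n$. This term raises the $p$-th entry of the code by one and leaves the others unchanged. If $q\not\equiv p$, then $u^*\lessdot u^*t_{pq}$ is a cover with $\alpha=0$, and it has the same effect on the code by Lemma \ref{moves}(1). If $q\equiv p$, then $q=p+n$. In that case every other residue class contains some $r<p$ with $u^*(p)<u^*(r)<u^*(p)+n$. So all other entries of the code are positive, and the term vanishes in the quotient. This proves the claim.
\end{proof}

Together with Theorem \ref{main}, this compares the affine and the ordinary structure constants.

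\begin{cor}
For all $u,v,w\in\Waf$, the coefficient of $\mathfrak S_{\bar w}$ in $\mathfrak S_{\bar u}\mathfrak S_{\bar v}$ is at most $p^w_{u,v}$.
\end{cor}

Finally we obtain a graded form of \cite[Conjecture 4.18]{LLMS10}. The case $t=1$ was proved in \cite{Lee17}.

\begin{thm}\label{strong}
For all $u,w\in\Waf$,
\[\Strong_{w/u}(X;t)=\sum_{v\in W^0}p^w_{u,v}(t)\,s^{(k)}_v(X;t).\]
In particular, $\Strong_{w/u}(X;t)$ is a symmetric function, and its coefficients in the $k$-Schur functions lie in $\Z_{\ge0}[t]$.
\end{thm}

\begin{proof}
Fix a monomial $X_1^{m_1}\cdots X_r^{m_r}$. Its coefficient in $\Strong_{w/u}$ is the coefficient of $\xi^w_t$ in $D_{0,m_r}\cdots D_{0,m_1}\,\xi^u_t$, where $D_{0,0}=1$. By Theorem \ref{tpieri}, this product of operators is multiplication by one element of $\bar S$. Taking $u=\mathrm{id}$ shows that this element is $\sum_v\gamma_v\,\xi^v_t$, where $\gamma_v$ is the coefficient of our monomial in $\Strong_{v/\mathrm{id}}$. Hence
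\[\Strong_{w/u}=\sum_vp^w_{u,v}(t)\,\Strong_{v/\mathrm{id}}.\]
The classes $\xi^{\rho_m}$ are pulled back from the affine Grassmannian, so their products involve only $\xi^v$ with $v\in W^0$. By Theorem \ref{lee}, there are then no strong tableaux of shape $v/\mathrm{id}$ for $v\notin W^0$. The remaining terms are the $k$-Schur functions, and Theorem \ref{main} gives the positivity.
\end{proof}

\end{document}
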